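\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\AC}{\mathrm{AC}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\AND}{\mathrm{AND}}
\newcommand{\NOR}{\mathrm{NOR}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sam}{\operatorname{Sam}}
\newcommand{\Pad}{\operatorname{Pad}}
\newcommand{\lev}{\operatorname{lev}}

\title{The Degree and Norm of Probabilistic Polynomials\\ for $\AC^0$ at Every Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harsha and Srinivasan proved that a circuit of size $s$ and depth $d$ has a real probabilistic polynomial with error $2^{-M}$, degree $M(\log s)^{O(d)}$ and $L_\infty$ norm $\exp(M(\log s)^{O(d)})$. We find the correct form of both bounds throughout the range $2\le M\le s$.

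Let $\lambda=\log(4s/M)$ and fix $d$. We construct probabilistic polynomials of degree $O(M\lambda^{2d-1})$ and norm $\exp(O(M\lambda^{2d}))$. We then show that some read-once formula needs degree $M\lambda^{2d-1-o(1)}$. The same formula needs norm $\exp(M\lambda^{2d-o(1)})$ even if the degree may be $M$ times a large fixed power of $\lambda$.

The main tool is a switching lemma for real polynomials. A polynomial of degree $D$ is at most $e^{\eta D}$ times as likely to survive a random restriction as to be nonzero at a random point, for a $*$-probability that depends only on $\eta$.
\end{abstract}

\section{Motivation and Results}

Let $\AC^0(s,d)$ be the class of circuits with unbounded-fanin $\AND$ and $\OR$ gates, depth at most $d$ and size at most $s$. Size counts gates and input variables, and negations are free. Logarithms are to base $2$.

\paragraph{Polynomial approximations to $\AC^0$.}
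An \emph{$\varepsilon$-error probabilistic polynomial} for a Boolean function $F$ is a random real polynomial $\mathbf P$ with $\Pr[\mathbf P(x)\ne F(x)]\le\varepsilon$ at each Boolean input $x$. Its degree and its norm $\|\mathbf P\|_\infty$ are the suprema of $\deg P$ and of $\max_{x\in\zo^n}|P(x)|$ over its support. The notion goes back to Razborov~\cite{Raz}. The constructions for $\AC^0$ over the reals are due to Beigel, Reingold and Spielman~\cite{BRS} and Tarui~\cite{Tar}.

Throughout the paper,
\[
\varepsilon=2^{-M}\ \text{ for an integer }2\le M\le s,\qquad\qquad \lambda=\log(4s/M)\ge2 .
\]
Nothing is lost by stopping at $M=s$, since an error below $2^{-s}$ forces an exact polynomial into the support.

Harsha and Srinivasan~\cite{HS} proved that every circuit in $\AC^0(s,d)$ has an $\varepsilon$-error probabilistic polynomial of degree $M(\log s)^{O(d)}$ and norm $\exp(M(\log s)^{O(d)})$. The point of their theorem is the linear dependence on $M$, which matters most when $M$ is much larger than any power of $\log s$. We ask for the true cost of each bit of accuracy, in degree and in norm, for all $M$.

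\paragraph{Upper bounds for probabilistic polynomials.}
Keeping track of the exponent in~\cite{HS} gives degree $M\cdot O(\log s)^{2d-1}$. For a single gate, Bhandari, Harsha, Molli and Srinivasan~\cite{BHMS} replaced $\log s$ by $\lambda$. We do this at every depth, for both parameters.

\begin{theorem}\label{thm:upper}
Every circuit in $\AC^0(s,d)$ has an $\varepsilon$-error probabilistic polynomial of degree at most $D=18^dM\lambda^{2d-1}$ and norm at most $2^{2\lambda D}$.
\end{theorem}

The replacement of $\log s$ by $\lambda$ is an asymptotic gain when $M=s^{1-o(1)}$. For example, a constant-depth circuit of size $O(n)$ on $n$ inputs has a probabilistic polynomial of degree $n/100$ and error $2^{-\Omega(n)}$. At this error the bound of~\cite{HS} exceeds the trivial bound $n$.

\paragraph{Lower bounds for probabilistic polynomials.}
For $\OR$ at constant error, Harsha and Srinivasan~\cite{HS} proved the degree bound $\widetilde\Omega(\sqrt{\log s})$, improving on Meka, Nguyen and Vu~\cite{MNV}. Bhandari et al.~\cite{BHMS} obtained a nearly tight dependence on both $s$ and $M$, but only for polynomials $P$ such that $1-P$ is a product of affine forms. At depth $d$, Amano's circuits for approximating Majority~\cite{Ama} and Smolensky's bound~\cite{Smo} give $\Omega((\log s)^{d-1})$ at constant error; see~\cite{RS}. Over $\mathbb F_2$ this is the right exponent~\cite{Raz,KS}.

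Our main result is that both bounds in Theorem~\ref{thm:upper} are nearly optimal, for every $M$.

\begin{theorem}\label{thm:lower}
Fix $d\ge1$ and $A\ge2d$. There are constants $c,\lambda_0>0$ such that, whenever $\lambda\ge\lambda_0$, some read-once formula in $\AC^0(s,d)$ has the following properties.
\begin{enumerate}
\item Each of its $\varepsilon$-error probabilistic polynomials has degree at least
\[
cM\left(\frac{\lambda}{\log^2\lambda}\right)^{2d-1}.
\]
\item Each of its $\varepsilon$-error probabilistic polynomials $\mathbf P$ of degree at most $M\lambda^A$ satisfies
\[
\log\|\mathbf P\|_\infty\ \ge\ cM\lambda\left(\frac{\lambda}{\log^2\lambda}\right)^{2d-1}.
\]
\end{enumerate}
\end{theorem}

Part 2 needs some restriction on the degree, because the exact polynomial has norm $1$. When $\lambda<\lambda_0$, the optimal degree is $\Theta(M)$. Indeed, an $\varepsilon$-error probabilistic polynomial for $\OR_{M-1}$ has the exact polynomial in its support.

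The two theorems do not quite meet. They differ by a factor $O((\log\lambda)^{4d-2})$ in the degree and in the logarithm of the norm. This factor does not grow as the error shrinks.

\paragraph{Bounded independence.}
Following Braverman~\cite{Bra}, the paper~\cite{HS} converts probabilistic polynomials into a bound on the independence needed to fool $\AC^0$. That bound is at least the degree, and also at least the logarithm of the norm. It was suggested there that better probabilistic polynomials might give independence $M(\log s)^{d+O(1)}$. Theorem~\ref{thm:lower} rules this out for every $M\le s^{1-\Omega(1)}$. It places no restriction on other ways of proving such a bound.

\paragraph{A switching lemma for polynomials.}
In a \emph{$\delta$-random subcube} of $\zo^n$, each coordinate is independently left free with probability $\delta$, and is otherwise fixed to a uniform bit. The lower bounds rest on the following statement.

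\begin{theorem}\label{thm:switch}
For every $0<\eta\le1/2$ there is $\delta\ge2^{-O(\log^2(1/\eta))}$ such that the following holds for all $n$ and $D$. If $q$ is a real polynomial of degree at most $D$ and $Q$ is a $\delta$-random subcube of $\zo^n$, then
\[
\Pr_Q[\,q\text{ is nonzero somewhere on }Q\,]\ \le\ e^{\eta D}\Pr_{x\in\zo^n}[\,q(x)\ne0\,].
\]
\end{theorem}

With $2^D$ in place of $e^{\eta D}$, this follows from the Schwartz--Zippel lemma. Over $\mathbb F_2$ the factor $2^D$ cannot be reduced, as a product of $D$ long disjoint parities shows.

The closest earlier result is the bound $8D\sqrt n$ on the average sensitivity of polynomial threshold functions~\cite{OAI}, which proved the asymptotic Gotsman--Linial conjecture; see also Grebennikov's work on the polynomial Littlewood--Offord problem~\cite{Gre}. That bound controls the effect of freeing one coordinate, and is vacuous for $D\ge\sqrt n$. Theorem~\ref{thm:switch} frees a constant fraction of the coordinates, applies to exponentially rare events, and remains useful when $D$ is linear in $n$. We need these features to handle large $M$.

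\subsection{Proof ideas}

For Theorem~\ref{thm:upper} we remove the layers of the circuit from the top down. A monomial in $\NOR$ gates is itself a single $\NOR$, so we approximate whole monomials, using the polynomials of~\cite{BHMS}. Removing layers in this order is familiar from Beigel and Tarui~\cite{BT}, and Osaki and Mori~\cite{OM} use a similar substitution for torus polynomials.

For Theorem~\ref{thm:switch}, let $N$ be the set where $q\ne0$. We restrict a noise kernel to $N$ and study the trace of its square root. The degree of $q$ bounds this trace from above. This step combines a dimension count in the style of Smolensky~\cite{Smo} and Nie and Wang~\cite{NW} with an orthonormal basis adapted to degree, an idea taken from~\cite{OAI}. To bound the trace from below, we exchange weak noise on all coordinates for strong noise on a few, one coordinate at a time. This step is modelled on Samorodnitsky's comparison of noise with erasures~\cite{Sam}. The outcome is a bound on a fractional moment of the density of $N$ in $Q$, and iterating it gives the theorem.

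For Theorem~\ref{thm:lower} we randomly project a large $\NOR$ tree onto a small one, of fanin about $\lambda^2$. We show that the probabilistic polynomial usually becomes \emph{exact}, so its degree is at least the number of leaves of the small tree. Random projections are used in circuit complexity~\cite{HRST}, and Srinivasan and Venkitesh~\cite{SV} applied them to probabilistic degree.

The small tree has far too many inputs for a union bound. We therefore hide each binary choice among many decoys with the same distribution. Theorem~\ref{thm:switch} lets us vary any number of such choices at once, at a total cost $e^{\eta D}$. One factor $\lambda$ in the fanin comes from the scales of Hamming weight, as in the hard distribution of~\cite{HS}. The other comes from hiding each relevant child of a gate among many irrelevant ones.

\section{Improved probabilistic polynomials for $\AC^0$}

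\paragraph{Notation.}
Polynomials are always reduced to multilinear form. The \emph{weight} of a polynomial is the sum of the absolute values of its coefficients. Weight is submultiplicative and is an upper bound on the norm.

The next lemma is essentially the construction of~\cite{BHMS}. We include the proof because we need the weight.

\begin{lemma}\label{lem:nor}
Let $n,a\ge1$ be integers and let $\lambda\ge2$ satisfy $n\le2^{\lambda-2}a$. Then $\binom n{\le a}\le2^{\lambda a}$, and $\NOR_n$ has a $2^{-a}$-error probabilistic polynomial of degree at most $6\lambda a$ and weight at most $2^{6\lambda^2a}$.
\end{lemma}

\begin{proof}
The first claim follows from $\binom n{\le a}\le(en/a)^a$ if $a\le n$, and is trivial otherwise.

Start with $\sum_{|S|\le a}(-1)^{|S|}\prod_{v\in S}x_v$. This polynomial equals $1$ at the origin, vanishes when $1\le|x|\le a$, and has weight at most $2^{\lambda a}$. For each integer $i\ge1$ with $2^{i-1}a<n$, let $g_i=\lceil n/(2^{i+1}a)\rceil$. Multiply by $6a$ factors $1-x_{v_1}-\dots-x_{v_{g_i}}$, with all indices independent and uniform in $[n]$. There are at most $\lambda-1$ values of $i$, and each factor has weight at most $2^\lambda$. This gives the degree and weight bounds.

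The product equals $1$ at the origin. Suppose $2^{i-1}a<|x|\le2^ia$, and put $p=|x|/n$. Then $g_ip\ge1/4$ and $(g_i-1)p\le1/2$. So each factor belonging to $i$ vanishes at $x$ with probability $g_ip(1-p)^{g_i-1}\ge1/8$. The error is at most $(7/8)^{6a}\le2^{-a}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Call the gates and input variables \emph{nodes}, and give the inputs height $0$. Up to negating the output, we may assume that each gate is a $\NOR$ of possibly negated nodes of smaller height. Define
\[
a_1=M+1,\qquad D_i=6\lambda a_i,\qquad a_{i+1}=\lceil2\lambda D_i\rceil .
\]
Then $48D_i\le D_{i+1}\le18\lambda^2D_i$, and so $D_d\le D$. Since $s=2^{\lambda-2}M$, Lemma~\ref{lem:nor} applies to all $n\le s$ and $a\ge M$.

We build polynomials $\mathbf P_0,\dots,\mathbf P_d$, where the variables of $\mathbf P_i$ are the nodes of height at most $d-i$. Let $\mathbf P_0$ be the variable of the output gate. Each monomial of $\mathbf P_{i-1}$ computes either a constant or a $\NOR$ of at most $s$ possibly negated nodes of height at most $d-i$. Obtain $\mathbf P_i$ by replacing each monomial with that constant, or with a fresh polynomial from Lemma~\ref{lem:nor} for $a=a_i$. Thus $\mathbf P_i$ has degree at most $D_i$, and hence at most $2^{\lambda D_i}$ monomials.

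Fix an input, and evaluate every $\mathbf P_i$ at the true values of the nodes. The first replacement changes the value with probability at most $2^{-M-1}$. By a union bound, the passage from $\mathbf P_i$ to $\mathbf P_{i+1}$ changes it with probability at most $2^{\lambda D_i-a_{i+1}}\le2^{-M-i-1}$. The total error is below $2^{-M}$.

Writing negated nodes as $1-v$ multiplies the weight of a polynomial of degree $D_i$ by at most $2^{D_i}$. The weight of $\mathbf P_d$ is therefore at most $\prod_i2^{(\lambda+1)D_i}\le2^{2\lambda D_d-1}$. Negating the output adds at most $1$.
\end{proof}

\section{A switching lemma for real polynomials}

\paragraph{Notation.}
A \emph{$D$-support} is a set $\{x\in\zo^n:q(x)\ne0\}$, where $q$ is a real polynomial of degree at most $D$. We write $\mu(N)=|N|/2^n$, and $\mu_Q(N)=|N\cap Q|/|Q|$ for a subcube $Q$. A \emph{projection} is a map between Boolean cubes in which each output bit is a constant, an input bit, or a negated input bit. It is \emph{positive} if it uses no negations.

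\begin{fact}\label{fac:support}
\begin{enumerate}
\item Finite unions of $D$-supports, and preimages of $D$-supports under projections, are $D$-supports.
\item A nonempty $D$-support has $\mu(N)\ge2^{-D}$.
\item Let $\Omega$ be a Boolean cube, $N\subseteq\Omega^m$ a $D$-support, $y\in N$ and $x\in\Omega^m$. One can reach a point of $N$ by replacing at most $D$ blocks of $x$ with the corresponding blocks of $y$.
\end{enumerate}
\end{fact}

\begin{proof}
For a union, take a generic linear combination of the polynomials. Projections do not increase degree. Part 2 is the Schwartz--Zippel lemma on the cube. For part 3, let $w\in\zo^m$ select $x_i$ or $y_i$ in block $i$, according as $w_i$ is $0$ or $1$. This is a projection, so it turns $q$ into a nonzero polynomial in $w$ of degree at most $D$. That polynomial is nonzero at the indicator vector of a minimal monomial.
\end{proof}

Put $\theta=400/401$. Most of this section is devoted to the following bound.

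\begin{lemma}\label{lem:moment}
Let $N$ be a $D$-support and $Q$ a $\delta$-random subcube, with $\delta\le1/16$. Then
\[
\E_Q\big[\mu_Q(N)^\theta\big]\le e^{2D\sqrt\delta}\,\mu(N).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:switch}, assuming Lemma~\ref{lem:moment}]
Let $h(\delta)$ be the least $h\ge0$ such that, for all $D$, a $\delta$-random subcube meets any $D$-support $N$ with probability at most $e^{hD}\mu(N)$. By Fact~\ref{fac:support}, $h(1)\le\ln2$.

A $\delta_0\delta'$-random subcube is a $\delta'$-random subcube of a $\delta_0$-random subcube $Q$. Given $Q$, it meets $N$ with probability at most
\[
\min\big\{1,\ e^{h(\delta')D}\mu_Q(N)\big\}\le e^{\theta h(\delta')D}\mu_Q(N)^\theta .
\]
For $\delta_0\le1/16$, Lemma~\ref{lem:moment} therefore gives $h(\delta_0\delta')\le2\sqrt{\delta_0}+\theta h(\delta')$. By induction, $h(\delta_0^j)\le802\sqrt{\delta_0}+\theta^j$. Take $\delta_0=(\eta/1604)^2$, $j=\lceil401\ln(2/\eta)\rceil$ and $\delta=\delta_0^j$.
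\end{proof}

\subsection{Proof of Lemma~\ref{lem:moment}}

For $\vec\rho\in[0,1/4]^n$ and an arbitrary set $N\subseteq\zo^n$, define
\[
K_{\vec\rho}=\bigotimes_{i=1}^n\begin{pmatrix}1&\rho_i\\\rho_i&1\end{pmatrix},\qquad
\nu(\rho)=\sqrt{1+\rho}+\sqrt{1-\rho},\qquad
\Phi_{\vec\rho}(N)=\frac{\tr\sqrt{P_NK_{\vec\rho}P_N}}{\prod_i\nu(\rho_i)} .
\]
Here $P_N$ is the diagonal orthogonal projector onto the functions that vanish outside $N$. We write $K_\rho$ and $\Phi_\rho$ when all $\rho_i$ equal $\rho$. Note that $\Phi_0=\mu$.

\begin{lemma}\label{lem:phi-upper}
If $N$ is a $D$-support and $0\le\rho\le1/4$, then $\Phi_\rho(N)\le e^{2\rho D}\mu(N)$.
\end{lemma}

\begin{proof}
Let $N=\{q\ne0\}$ be nonempty, with $\deg q\le D$, and let $W$ be the range of $P_N$. Let $V_k$ be the space of functions of degree at most $k$, with orthogonal projector $\Pi_k$. Let $\kappa\sim\mathrm{Bin}(n,1/2)$. Expanding in the characters $\chi_S$ shows that every diagonal entry of $\Pi_k$ equals $\Pr[\kappa\le k]$. The eigenvalues of $P_N\Pi_kP_N$ lie in $[0,1]$, so
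\[
\dim P_NV_k\ge\tr(P_N\Pi_kP_N)=|N|\Pr[\kappa\le k].
\]
Multiplication by $q$ is injective on $W$. It maps $P_NV_k$ into $W\cap V_{k+D}$, because $q\cdot P_Nf=qf$. Hence $\dim(W\cap V_{k+D})\ge|N|\Pr[\kappa\le k]$ for all $k$.

Choose an orthonormal basis $f_1,\dots,f_{|N|}$ of $W$ that contains a basis of every $W\cap V_k$. The last inequality says that $\deg f_j$, for uniform $j$, is stochastically dominated by $\kappa+D$.

Conjugation by the diagonal matrix with entries $(-1)^{|x|}$ fixes $P_N$ and turns $K_\rho$ into $K_{-\rho}$. The matrix $B=K_{-\rho}^{1/2}$ has eigenvalue $b(|S|)$ on $\chi_S$, where $b(k)=(1-\rho)^{(n-k)/2}(1+\rho)^{k/2}$ is nondecreasing in $k$. The numerator of $\Phi_\rho(N)$ is the trace norm of $BP_N=\sum_j(Bf_j)f_j^T$. It is therefore at most
\[
\sum_j\|Bf_j\|_2\le\sum_jb(\deg f_j)\le|N|\,\E[b(\kappa+D)]
=\mu(N)\,\nu(\rho)^n\left(\frac{1+\rho}{1-\rho}\right)^{D/2}.
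\]
The last factor is at most $e^{2\rho D}$.
\end{proof}

The next lemma describes how $\Phi$ depends on one coordinate. It makes no assumption about degree.

\begin{lemma}\label{lem:two-point}
Fix a set $N$, a coordinate $i$, and the vector $\vec\rho\,'=(\rho_j)_{j\ne i}$. Let $N_0,N_1$ be the sections of $N$ at $x_i=0,1$, and let $a_b=\Phi_{\vec\rho\,'}(N_b)$. There is a number $\Delta\ge\frac18(\sqrt{a_0}-\sqrt{a_1})^2$ such that, for all $\rho_i\in[0,1/4]$,
\[
\frac38\rho_i^2\Delta\ \le\ \Phi_{\vec\rho}(N)-\frac{a_0+a_1}2\ \le\ \frac23\rho_i^2\Delta .
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_i$. Put $X_b=K_{\vec\rho\,'}^{1/2}P_{N_b}/\prod_{j\ne i}\nu(\rho_j)$ and $R_b=X_bX_b^T$. Then $a_b=\tr\sqrt{R_b}$ and $\nu(\rho)\Phi_{\vec\rho}(N)=\tr\sqrt G$, where
\[
G=\begin{pmatrix}X_0^TX_0&\rho X_0^TX_1\\\rho X_1^TX_0&X_1^TX_1\end{pmatrix}.
\]
For $t>0$ let $Y_b=tR_b(I+tR_b)^{-1}$, a positive semidefinite contraction. A Schur complement and the identity $\det(I+UV)=\det(I+VU)$ give
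\[
\det(I+tG)=\det(I+tR_0)\det(I+tR_1)\det(I-\rho^2Y_0Y_1).
\]
For $a\ge0$ we have $\sqrt a=\int_0^\infty\ln(1+ta)\,d\omega$, where $d\omega=t^{-3/2}dt/(2\pi)$. Therefore
\begin{equation}\label{eq:series}
\tr\sqrt G=a_0+a_1-\int\sum_{k\ge1}\frac{\rho^{2k}}k\tr\big((Y_0Y_1)^k\big)\,d\omega .
\end{equation}
The same formula holds with the pair $(X_0,X_1)$ replaced by $(X_b,X_b)$, and its left side is then $\nu(\rho)a_b$. Subtracting the average of these two cases from~\eqref{eq:series} yields
\begin{equation}\label{eq:gap}
\nu(\rho)\left(\Phi_{\vec\rho}(N)-\frac{a_0+a_1}2\right)=\int\sum_{k\ge1}\frac{\rho^{2k}}k\,e_k\,d\omega,
\end{equation}
where $e_k=\frac12\tr Y_0^{2k}+\frac12\tr Y_1^{2k}-\tr((Y_0Y_1)^k)$. In particular $e_1=\frac12\|Y_0-Y_1\|_F^2$, in the Frobenius norm.

We claim that $|e_k|\le k(2k-1)e_1$. Put $Y=(Y_0+Y_1)/2$, $Z=(Y_0-Y_1)/2$ and
\[
\varphi(v)=\tfrac12\tr(Y+vZ)^{2k}+\tfrac12\tr(Y-vZ)^{2k}-\tr\big(((Y+vZ)(Y-vZ))^k\big).
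\]
This function is even, $\varphi(0)=0$ and $\varphi(1)=e_k$. For $|v|\le1$ the matrices $Y\pm vZ$ are contractions. The second derivative of each of the three traces is a sum of $2k(2k-1)$ terms. Each term is the trace of a product of contractions and two factors $\pm Z$, so it is at most $\|Z\|_F^2=e_1/2$ in absolute value. Thus $|\varphi''|\le2k(2k-1)e_1$ on $[0,1]$, and Taylor's theorem proves the claim.

Let $\Delta=\int e_1\,d\omega$, which does not depend on $\rho$. Since $\sum_{k\ge2}(2k-1)16^{1-k}<1/4$, the right side of~\eqref{eq:gap} lies between $\frac34\rho^2\Delta$ and $\frac54\rho^2\Delta$. Since $15/8\le\nu(\rho)\le2$, the two inequalities of the lemma follow.

Finally, $\int(ta/(1+ta))^2d\omega=\sqrt a/4$, so $\int\|Y_b\|_F^2\,d\omega=a_b/4$. The triangle inequality in $L^2(\omega)$ now shows that $\Delta$ is finite and at least $\frac18(\sqrt{a_0}-\sqrt{a_1})^2$.
\end{proof}

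\begin{lemma}\label{lem:phi-lower}
Every set $N$ satisfies $\Phi_{1/4}(N)\ge\mu(N)^\theta$.
\end{lemma}

\begin{proof}
We use induction on the dimension. In dimension $0$ the two sides are equal. Put $p=1/\theta=1+1/400$. By Lemma~\ref{lem:two-point} and the hypothesis $a_b^p\ge\mu(N_b)$, it suffices to prove
\[
\frac{a_0+a_1}2+\frac3{1024}(\sqrt{a_0}-\sqrt{a_1})^2\ \ge\ \left(\frac{a_0^p+a_1^p}2\right)^{1/p}.
\]
By homogeneity take $a_0=1+v$ and $a_1=1-v$. The left side is at least $1+3v^2/1024$. Bernoulli's inequality $(1\pm v)^{p-1}\le1\pm(p-1)v$ shows that the right side is at most $1+v^2/400$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Whatever the other coordinates of $\vec\rho$ are, Lemma~\ref{lem:two-point} gives
\[
\Phi(N)\big|_{\rho_i=\sqrt\delta}\ \ge\ (1-\delta)\,\Phi(N)\big|_{\rho_i=0}+\delta\,\Phi(N)\big|_{\rho_i=1/4},
\]
because $\frac38\delta\Delta\ge\delta\Delta/24$. Applying this to each coordinate in turn, we get $\Phi_{\sqrt\delta}(N)\ge\E_T[\Phi_{\frac14 1_T}(N)]$, where $T$ contains each coordinate independently with probability $\delta$.

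The matrix $K_{\frac14 1_T}$ is block diagonal, with one block for each subcube $Q$ whose free coordinates are $T$. As $\nu(0)=2$, the quantity $\Phi_{\frac14 1_T}(N)$ is the average of $\Phi_{1/4}(N\cap Q)$ over these subcubes, each computed inside $Q$. Lemma~\ref{lem:phi-lower} gives $\Phi_{\sqrt\delta}(N)\ge\E_Q[\mu_Q(N)^\theta]$, and Lemma~\ref{lem:phi-upper} completes the proof.
\end{proof}

\section{The probabilistic degree and norm of $\AC^0$}

\paragraph{Notation.}
A \emph{random set} is a random nonempty subset of a Boolean cube. For a distribution $\mathcal D$ on a cube, $\Sam_r(\mathcal D)$ is the set formed by $2^r$ independent samples from $\mathcal D$.

\subsection{Comparing random sets}

\begin{definition}
Let $A,B$ be random sets in a cube $\Omega$, and let $c\ge0$. We write $A\preceq_cB$ if, for all $m,D$ and every $D$-support $N\subseteq\Omega^m$,
\[
\Pr[A_1\times\dots\times A_m\text{ meets }N]\le e^{cD}\Pr[B_1\times\dots\times B_m\text{ meets }N].
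\]
Here the $A_i$ are independent copies of $A$, and the $B_i$ are independent copies of $B$.
\end{definition}

It is essential that the cost does not depend on $m$. Costs add along a chain of comparisons, and $A\preceq_0B$ if the sets can be coupled so that $A\subseteq B$.

A \emph{scheme} is a random pair $(r,\Pi)$, where $\Pi$ is a nonempty finite set of projections $\Omega^r\to\Omega'$. Applying the scheme to $A$ produces the random set $\bigcup_{\pi\in\Pi}\pi(A_1\times\dots\times A_r)$. The copies $A_i$ are independent of one another and of the scheme.

\begin{lemma}\label{lem:scheme}
The relation $\preceq_c$ is preserved when the same scheme is applied to both sides.
\end{lemma}

\begin{proof}
Let $N\subseteq(\Omega')^m$ be a $D$-support. Condition on the outcomes $(r_i,\Pi_i)$ of the $m$ copies of the scheme. The product of the resulting sets meets $N$ exactly when the product of all $\sum_ir_i$ underlying sets meets $\bigcup_{\pi_i\in\Pi_i}(\pi_1\times\dots\times\pi_m)^{-1}(N)$. This union is a $D$-support by Fact~\ref{fac:support}. Apply the definition and average.
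\end{proof}

We record three uses of the lemma.
\begin{enumerate}
\item[(a)] Taking a union or a product of a fixed number of independent copies is a scheme.
\item[(b)] Given random sets $S_h^0,S_h^1$ for $h\in[t]$, and a set $W\subseteq\zo^t$ independent of them, define
\[
\Sel(W)=\bigcup_{w\in W}S_1^{w_1}\times\dots\times S_t^{w_t}.
\]
This is a scheme applied to $W$. Its projections are $w\mapsto(p_1^{w_1},\dots,p_t^{w_t})$, for all choices of points $p_h^b\in S_h^b$.
\item[(c)] Suppose $A^b\preceq_cB^b$ for $b=0,1$, and let $w$ be a random string. Then $\prod_hA_h^{w_h}\preceq_{2c}\prod_hB_h^{w_h}$, where given $w$ the factors are independent copies. To see this, first replace the factors with $w_h=0$, treating $w$ and the other factors as part of the scheme. Then replace the rest.
\end{enumerate}

We use Theorem~\ref{thm:switch} only through the following comparison of a random edge with a random vertex.

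\begin{lemma}\label{lem:edge}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<\eta\le1/2$ and $R\ge2^{C_0\log^2(1/\eta)}$. Let $w\in\zo^R$ and $i\in[R]$ be uniform and independent, and let $w^{\oplus i}$ be $w$ with bit $i$ flipped. Then $\{w,w^{\oplus i}\}\preceq_\eta\{w\}$.
\end{lemma}

\begin{proof}
Take $\delta$ from Theorem~\ref{thm:switch} with parameter $\eta/2$. For large $C_0$ we have $\gamma:=(1-\delta)^R\le\eta/4$.

A product of $m$ random edges is a subcube through a uniform point $x$, with one uniform free coordinate in each block. Independently in each block, with probability $\gamma$, fix that coordinate to its value in $x$. If the original subcube meets a $D$-support $N$, then by part 3 of Fact~\ref{fac:support} the new one meets $N$ with probability at least $(1-\gamma)^D\ge e^{-\eta D/2}$.

The new subcube can also be generated inside a $\delta$-random subcube through $x$: in each block that has free coordinates, keep a uniformly chosen one. It therefore meets $N$ with probability at most $e^{\eta D/2}\mu(N)$.
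\end{proof}

The next lemma takes the place of a union bound. An ordinary union bound would have to be paid once for each of the $m$ factors.

\begin{lemma}\label{lem:decouple}
Let $A=A^1\cup\dots\cup A^k$, where the random sets $A^j$ may be dependent. Let $A^*=A^j$ for an independent uniform $j\in[k]$. Let $0<\eta\le1/2$, and let $B$ be the union of $\ell\ge1+k\ln(2/\eta)$ independent copies of $A^*$. Then $A\preceq_\eta B$.
\end{lemma}

\begin{proof}
Put $\gamma=\eta/2$. Let $\widetilde A$ equal $A^*$ with probability $\gamma$, and $A$ otherwise. Apply part 3 of Fact~\ref{fac:support} with $x\in\prod_iA_i^*$. It shows that if $\prod_iA_i$ meets a $D$-support, then $\prod_i\widetilde A_i$ does so with probability at least $(1-\gamma)^D\ge e^{-\eta D}$. Hence $A\preceq_\eta\widetilde A$.

Let $E$ be any fixed set, and put $p=\Pr[A^*\text{ meets }E]$. Then
\[
\Pr[\widetilde A\text{ meets }E]\le(1-\gamma)\min\{1,kp\}+\gamma p\le1-(1-p)^\ell=\Pr[B\text{ meets }E].
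\]
By concavity, the second inequality need only be checked at $p=0,1/k,1$. At $p=1/k$ it follows from $(1-1/k)^{\ell-1}\le\gamma$. Replacing the $m$ factors one at a time now gives $\widetilde A\preceq_0B$.
\end{proof}

\subsection{Projecting onto a small tree}

In this subsection fix $\eta$ and $R$ as in Lemma~\ref{lem:edge}, and an integer $u\ge2$ with $2^u\ge\ln(2/\eta)$. Put
\[
r=3u,\qquad t=(uR)^u,\qquad n=tR^r .
\]

We first hide one block among many. Fix a distribution $\mathcal D$ on a cube $\Omega$. For $A\subseteq\Omega$, let $\Pad(A)\subseteq\Omega^{R^r}$ be the product that has $A$ in a uniformly random block and an independent sample from $\mathcal D$ in every other block. This is a scheme.

\begin{lemma}\label{lem:pad}
$\Pad(\Sam_r(\mathcal D))\preceq_{r\eta}\{x\}$, where $x\sim\mathcal D^{\otimes R^r}$.
\end{lemma}

\begin{proof}
We define random product sets $E_j\subseteq\Omega^{R^j}$. Each block of $E_j$ holds a set of independent samples from $\mathcal D$, and one marked block holds $2^j$ samples. The set $E_0$ consists of one marked block with one sample. To form $E_{j+1}$, take the product $E_j^{\times R}$ of $R$ independent copies of $E_j$. Choose one copy uniformly, add $2^j$ fresh samples to its marked block, and erase the other marks.

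For $h\in[R]$ let $S_h^0$ be an independent copy of $E_j$, and obtain $S_h^1$ from it by resampling its marked block. Then $\Sel(\{w\})$ is distributed as $E_j^{\times R}$, and $\Sel(\{w,w^{\oplus i}\})$ as $E_{j+1}$. Lemma~\ref{lem:edge} and (b) give $E_{j+1}\preceq_\eta E_j^{\times R}$. By (a) and induction, $E_r\preceq_{r\eta}\{x\}$.

The marked block of $E_r$ is uniform and independent of the values of the samples. Keeping only the first sample in each unmarked block gives a subset of $E_r$ distributed as $\Pad(\Sam_r(\mathcal D))$.
\end{proof}

Next we project a single gate. Index $u^2$ variables by pairs $a\in[u]\times[u]$, and call the first entry the level $\lev(a)$. For $j\in[u]$ and nonzero $y\in\zo^u$, the \emph{cell} $C_{j,y}$ is the set of strings in $\zo^{u^2}$ that equal $y$ on level $j$ and vanish on all higher levels. There are fewer than $u2^u$ cells, and they partition the nonzero strings.

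\begin{lemma}\label{lem:gate}
There are random disjoint nonempty sets $X_a\subseteq[t]$, for $a\in[u]\times[u]$, such that the projection $\sigma(z)=\sum_az_a1_{X_a}$ satisfies
\[
\sigma(C)\preceq_{u^2\eta}\{\sigma(z)\}.
\]
Here $C$ is a uniform cell and $z$ is uniform in $C$, both independent of $\sigma$.
\end{lemma}

\begin{proof}
Take independent $\beta_{ab}\sim\mathrm{Bin}(R-1,1/2)$, and define sizes level by level by
\[
s_b=1+\sum_{\lev(a)<\lev(b)}\beta_{ab}s_a .
\]
If $U_j$ is the sum of the sizes on levels at most $j$, then $U_j+1\le uR(U_{j-1}+1)$ for every outcome. So $U_u<t$. Choose the $X_a$ uniformly among the disjoint families with these sizes.

For a set $I$ of indices, let $A_I$ consist of the points $\sigma(z')$ such that $z'\in C$ agrees with $z$ outside $I$. It suffices to prove $A_{I\cup\{a\}}\preceq_\eta A_I$ for $a\notin I$. We give a scheme that turns the edge and the vertex of Lemma~\ref{lem:edge} into these two sets.

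The scheme first samples $C=C_{j,y}$. If $\lev(a)\ge j$, the two sets coincide, and the scheme produces them with constant projections. Otherwise fix an index $b$ on level $j$ at which $y$ is $1$. Sample all of $z$ except $z_a$, and all $\beta_{a'b'}$ with $\lev(b')\le j$ except $\beta_{ab}$. This determines $s_b-\beta_{ab}s_a$, and every size on levels at most $j$ other than $s_b$. Now sample the following disjoint subsets of $[t]$ uniformly:
\begin{itemize}
\item a set $X_{a'}$ of size $s_{a'}$ for each $a'\notin\{a,b\}$ on a level at most $j$;
\item a set $X^-$ of size $s_b-\beta_{ab}s_a$;
\item sets $Y_1,\dots,Y_R$, each of size $s_a$.
\end{itemize}
They fit, because their total size is the value of $U_j$ when $\beta_{ab}=R-1$. The projections of the scheme are
\[
w\ \longmapsto\ 1_{X^-}+\sum_{\substack{a'\notin\{a,b\}\\\lev(a')\le j}}z'_{a'}1_{X_{a'}}+\sum_{h=1}^Rw_h1_{Y_h},
\]
for the strings $z'\in C$ that agree with $z$ outside $I\cup\{a\}$.

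Given independent uniform $w$ and $i$, set
\[
X_a=Y_i,\qquad z_a=w_i,\qquad \beta_{ab}=\sum_{h\ne i}w_h,\qquad X_b=X^-\cup\bigcup_{h\ne i,\ w_h=1}Y_h .
\]
Then $z_a$ and $\beta_{ab}$ are independent and have the required distributions. Given $z$ and all the sizes, the sets on levels at most $j$ form a uniform disjoint family, because the construction is invariant under permutations of $[t]$. Higher levels do not affect $\sigma$ on $C$. Under this identification, the image of $\{w\}$ is $A_I$ and the image of $\{w,w^{\oplus i}\}$ is $A_{I\cup\{a\}}$.
\end{proof}

Let $F_j$ and $f_j$ be the complete read-once trees of $\NOR$ gates of depth $j$, with fanins $n$ and $u^2$ respectively. Both $F_0$ and $f_0$ are a single variable. Since $\NOR(y)=\prod_a(1-y_a)$, the product of all $u^{2j}$ variables has coefficient $\pm1$ in $f_j$.

\begin{lemma}\label{lem:tree}
Let $c_j=8(2^j-1)u^2\eta$. For every $j\ge0$ there are a random positive projection $\phi_j$ with $F_j\circ\phi_j=f_j$, and distributions $\mathcal D_j^b$ on $F_j^{-1}(b)$ for $b=0,1$, such that the sets $H_j^b=\phi_j(f_j^{-1}(b))$ satisfy
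\[
H_j^0\preceq_{c_j}\Sam_r(\mathcal D_j^0),\qquad H_j^1\preceq_{c_j}\Sam_0(\mathcal D_j^1).
\]
\end{lemma}

\begin{proof}
For $j=0$ take the identity. Assume the statement for $j$. Let $G$ be the $\OR$ of $R^r$ copies of $F_j$, so that $F_{j+1}$ is the $\NOR$ of $t$ copies of $G$.

Let $\psi$ be the random projection that applies $\phi_j$ in a uniformly chosen one of the $R^r$ blocks, and fills the other blocks with independent samples from $\mathcal D_j^0$. Then $G\circ\psi=f_j$. Put $S^b=\psi(f_j^{-1}(b))$, which is $\Pad(H_j^b)$ for $\mathcal D=\mathcal D_j^0$. There are random points $x^b\in G^{-1}(b)$ with
\begin{equation}\label{eq:points}
S^b\preceq_{c_j+r\eta}\{x^b\}\qquad(b=0,1).
\end{equation}
For $b=1$ this follows from Lemma~\ref{lem:scheme}, because padding a single point gives a single point. For $b=0$ it follows from Lemmas~\ref{lem:scheme} and~\ref{lem:pad}.

Take independent copies $\psi_1,\dots,\psi_t$ of $\psi$, and use their sets $S_h^b$ to define $\Sel$. Independently take the sets $X_a$ of Lemma~\ref{lem:gate}, and fix $z^\circ\in f_j^{-1}(0)$. An input $z$ of $f_{j+1}$ consists of $u^2$ inputs $z_a$ of $f_j$. Define block $h$ of $\phi_{j+1}(z)$ to be $\psi_h(z_a)$ if $h\in X_a$, and $\psi_h(z^\circ)$ if $h$ lies in no $X_a$. This is a positive projection.

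With $y=(f_j(z_a))_a$, we have $\phi_{j+1}(z)\in\Sel(\{\sigma(y)\})$. As $\sigma(y)=0$ exactly when $y=0$, it follows that $F_{j+1}\circ\phi_{j+1}=f_{j+1}$ and
\[
H_{j+1}^1\subseteq\Sel(\{0\}),\qquad H_{j+1}^0\subseteq\bigcup_{\text{cells }C}\Sel(\sigma(C)).
\]
For $w\in\zo^t$, let $x^w$ be the random point whose blocks are independent copies of $x^{w_1},\dots,x^{w_t}$. Thus $F_{j+1}(x^w)=\NOR(w)$. By~\eqref{eq:points} and (c), $H_{j+1}^1\preceq_{2c_j+2r\eta}\{x^{0\cdots0}\}$. Let $\mathcal D_{j+1}^1$ be the distribution of this point.

For a uniform cell $C$ and uniform $y\in C$, Lemma~\ref{lem:gate} with (b), and then~\eqref{eq:points} with (c), give
\[
\Sel(\sigma(C))\ \preceq_{u^2\eta}\ \Sel(\{\sigma(y)\})\ \preceq_{2c_j+2r\eta}\ \{x^{\sigma(y)}\}.
\]
Let $\mathcal D_{j+1}^0$ be the distribution of the last point. Since $2^r\ge1+u2^u\ln(2/\eta)$, Lemma~\ref{lem:decouple} compares $H_{j+1}^0$, at cost $\eta$, with the union of $2^r$ independent copies of $\Sel(\sigma(C))$. By (a), that union is compared with $\Sam_r(\mathcal D_{j+1}^0)$ at the cost just displayed. The total is $2c_j+(u^2+6u+1)\eta\le c_{j+1}$.
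\end{proof}

Let $F$ be the $\AND$ of $m$ copies of $F_d$ on disjoint variables, and define $f$ from $f_d$ in the same way. Let $\phi$ act on the copies by independent copies of $\phi_d$, so that $F\circ\phi=f$. The function $f$ has $K=mu^{2d}$ variables, and their product has coefficient $\pm1$ in $f$.

\begin{lemma}\label{lem:exact}
Let $\mathbf P'$ be an $\varepsilon'$-error probabilistic polynomial for $F$ of degree at most $D'$, independent of $\phi$. Then
\[
\Pr[\,\mathbf P'\circ\phi\ne f\text{ as functions}\,]\le2^{(3u+1)m}\,e^{2c_dD'}\,\varepsilon'.
\]
\end{lemma}

\begin{proof}
Fix $b\in\zo^m$ and an outcome $P$ of $\mathbf P'$. The set $N=\{x:P(x)\ne\AND(b)\}$ is a $D'$-support. Consider the inputs on which the copies of $f_d$ take the values $b$. Their image under $\phi$ is a product of independent copies of $H_d^{b_1},\dots,H_d^{b_m}$. By Lemma~\ref{lem:tree}, (c), and a union bound over the samples, this image meets $N$ with probability at most
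\[
e^{2c_dD'}\,2^{rm}\Pr_{x\sim\mathcal D_d^{b_1}\times\dots\times\mathcal D_d^{b_m}}[x\in N].
\]
Every such $x$ has $F(x)=\AND(b)$, so the last probability averages over $P$ to at most $\varepsilon'$. Now sum over $b$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

For the norm we need a bound on the coefficients of a bounded polynomial.

\begin{lemma}\label{lem:markov}
Let $q=\sum_Sq_S\prod_{i\in S}x_i$ have degree at most $D$, and suppose $|q|\le L$ on the Boolean cube. For $1\le K\le D$,
\[
\sum_{|S|=K}q_S^2\le L^2(2eD/K)^{2K}.
\]
\end{lemma}

\begin{proof}
Let $g_S(p)$ be the mixed derivative $\partial_Sq$ evaluated at $(p,\dots,p)$, and put
\[
\Gamma(p)=(p(1-p))^K\sum_{|S|=K}g_S(p)^2 .
\]
This is the Fourier weight of $q$ on level $K$ under the $p$-biased measure. By Parseval's identity, $0\le\Gamma\le L^2$ on $[0,1]$. Also $\Gamma$ has degree at most $2D$, and its coefficient of $p^K$ is $\sum_{|S|=K}q_S^2$.

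V.~A.~Markov's inequality~\cite{Riv} says that a polynomial of degree at most $k$, bounded by $1$ on $[-1,1]$, has $K$th derivative at most $k^{2K}/(2K-1)!!$ in absolute value there. After rescaling the interval, the coefficient is at most
\[
L^2\,\frac{2^K(2D)^{2K}}{K!\,(2K-1)!!}=L^2\,\frac{(4D)^{2K}}{(2K)!}\le L^2(2eD/K)^{2K}.\qedhere
\]
\end{proof}

From now on, constants may depend on $d$ and $A$, and $\lambda$ is large in terms of them.

\paragraph{The formula.}
Set
\[
\eta=\lambda^{-A-3},\quad R=2^{\lceil C_0\log^2(1/\eta)\rceil},\quad
u=\left\lfloor\frac{\lambda}{20d\log R}\right\rfloor,\quad
m=\left\lceil\frac Mu\right\rceil,\quad B=\lfloor2^{\lambda/4}\rfloor .
\]
Then $u=\Theta(\lambda/\log^2\lambda)$, so the assumptions of the preceding subsection hold. Also $u\le\lambda\le R$, which gives $n^d\le R^{5ud}\le2^{\lambda/4}$.

Obtain $\widehat F$ from $F$ by replacing each variable $x_i$ with the $\OR$ of new variables $x_{i,j}$, for $j\in\mathbb Z_B$. These $\OR$ gates merge into the bottom $\NOR$ gates, and the $\AND$ at the top merges with the $\NOR$ gates below it. By De Morgan's laws, $\widehat F$ is a read-once formula of depth $d$. Its size is at most $2mn^dB\le2M2^{\lambda/2}\le s$.

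For a vector $\beta$ with entries $\beta_i\in\mathbb Z_B$, let $\iota_\beta$ be the projection that puts $x_i$ in position $(i,\beta_i)$ and zeros elsewhere. Then $\widehat F\circ\iota_\beta=F$.

\paragraph{Adjusting the error.}
Let $\mathbf P$ be an $\varepsilon$-error probabilistic polynomial for $\widehat F$, of degree $D$ and norm $L\ge1$. In both parts we may assume $D\le M\lambda^A$, since otherwise part 1 holds already.

We use the error reduction of~\cite{HS}. Let $g$ be the least odd integer that is at least $60um/M$. As $um\ge M$, we have $g\le62um/M$. Let $\mathbf P'$ be the multilinear Majority polynomial applied to $g$ independent copies of $\mathbf P$. When more than half of its arguments equal $b\in\zo$, the Majority polynomial equals $b$, whatever real values the others take. Its weight is at most $3^g$. So $\mathbf P'$ has degree at most $D'=gD$ and norm at most $(3L)^g$. By the Chernoff bound and $M\ge2$, its error is at most
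\[
(4\varepsilon(1-\varepsilon))^{g/2}\le2^{-Mg/10}\le2^{-6um}.
\]
Moreover,
\[
2c_dD'\le2^{d+4}u^2\eta\cdot62um\lambda^A\le2^{d+10}um/\lambda\le um\ln2 .
\]
Lemma~\ref{lem:exact} applied to $\mathbf P'\circ\iota_\beta$ now shows that, for every fixed $\beta$,
\begin{equation}\label{eq:half}
\Pr[\,\mathbf P'\circ\iota_\beta\circ\phi=f\,]\ge1-2^{4um+um-6um}\ge\frac12 .
\end{equation}

\paragraph{The degree.}
Projections do not increase degree, so~\eqref{eq:half} gives $gD\ge\deg f=K$. Hence
\[
D\ge K/g\ge Mu^{2d-1}/62,
\]
which proves part 1.

\paragraph{The norm.}
Choose $\beta$ uniformly, independently of $\mathbf P'$ and $\phi$. We define a projection $\widehat\phi$ from variables $z_{v,j}$, for $v\in[K]$ and $j\in\mathbb Z_B$, to the inputs of $\widehat F$. Recall that $\phi$ is positive. If $\phi$ sets $x_i=z_v$, put $x_{i,\beta_i+j}=z_{v,j}$ for all $j$. If $\phi$ sets $x_i$ to a constant, put that constant in position $(i,\beta_i)$ and zero in the other positions $(i,j)$. Let $q=\mathbf P'\circ\widehat\phi$.

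Fix $(j_1,\dots,j_K)\in\mathbb Z_B^K$, and set $z_{v,j}=0$ whenever $j\ne j_v$. This turns $\widehat\phi$ into $\iota_{\beta'}\circ\phi$, where $\beta'$ is a shift of $\beta$ determined by $\phi$ and the $j_v$. The vector $\beta'$ is again uniform and independent of $\mathbf P'$ and $\phi$. By~\eqref{eq:half}, the coefficient of $\prod_vz_{v,j_v}$ in $q$ is $\pm1$ with probability at least $1/2$.

Some outcome of $q$ therefore has at least $B^K/2$ coefficients equal to $\pm1$ in degree $K$. Since $1\le D'/K\le62\lambda^A$, Lemma~\ref{lem:markov} gives
\[
B^K/2\le(3L)^{2g}\,(124e\lambda^A)^{2K}.
\]
As $\log B\ge\lambda/4-1$ and $\lambda$ is large, this implies $g\log(3L)\ge K\lambda/10$. Thus
\[
\log(3L)\ge M\lambda u^{2d-1}/620,
\]
which proves part 2. \qed

\section{Open questions}

\paragraph{The remaining factor.}
We do not know whether the optimal degree and the logarithm of the optimal norm are exactly $\Theta(M\lambda^{2d-1})$ and $\Theta(M\lambda^{2d})$. Our loss is the factor $\log R$ in the choice of $u$. If Theorem~\ref{thm:switch} holds with $\delta=\eta^{O(1)}$, then the same proof replaces $\log^2\lambda$ by $\log\lambda$ in Theorem~\ref{thm:lower}. Removing the loss entirely seems to need a further idea, since Lemma~\ref{lem:exact} is only useful when $\eta D=O(M)$.

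\paragraph{Growing depth.}
Theorem~\ref{thm:upper} holds for all $d$, whereas Theorem~\ref{thm:lower} is proved for fixed $d$. It would be interesting to know whether the exponent remains $(2-o(1))d$ when $d$ is as large as a small multiple of $\lambda/\log\lambda$.

{\small
\begin{thebibliography}{99}

\bibitem{Ama} K.~Amano. Bounds on the size of small depth circuits for approximating majority. In \emph{Proc.\ ICALP}, 2009.

\bibitem{BRS} R.~Beigel, N.~Reingold and D.~Spielman. The perceptron strikes back. In \emph{Proc.\ 6th Structure in Complexity Theory Conference}, 1991.

\bibitem{BT} R.~Beigel and J.~Tarui. On ACC. \emph{Comput.\ Complexity} 4, 1994.

\bibitem{BHMS} S.~Bhandari, P.~Harsha, T.~Molli and S.~Srinivasan. On the probabilistic degree of OR over the reals. In \emph{Proc.\ FSTTCS}, 2018. arXiv:1812.01982.

\bibitem{Bra} M.~Braverman. Polylogarithmic independence fools $\AC^0$ circuits. \emph{J.~ACM} 57, 2010.

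\bibitem{Gre} A.~Grebennikov. Optimal bound for the polynomial Littlewood--Offord problem. arXiv:2610.08708, 2026.

\bibitem{HS} P.~Harsha and S.~Srinivasan. On polynomial approximations to $\AC^0$. \emph{Random Structures Algorithms} 54, 2019. arXiv:1604.08121.

\bibitem{HRST} J.~H\r{a}stad, B.~Rossman, R.~Servedio and L.-Y.~Tan. An average-case depth hierarchy theorem for Boolean circuits. \emph{J.~ACM} 64, 2017.

\bibitem{KS} S.~Kopparty and S.~Srinivasan. Certifying polynomials for $\AC^0[\oplus]$ circuits, with applications. In \emph{Proc.\ FSTTCS}, 2012.

\bibitem{MNV} R.~Meka, O.~Nguyen and V.~Vu. Anti-concentration for polynomials of independent random variables. \emph{Theory Comput.} 12, 2016.

\bibitem{NW} Z.~Nie and A.~Y.~Wang. Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry. \emph{J.~Combin.\ Theory Ser.~A} 134, 2015.

\bibitem{OAI} OpenAI. Average sensitivity of polynomial threshold functions. Preprint, September 2026. \url{https://github.com/openai/math}.

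\bibitem{OM} S.~Osaki and R.~Mori. Low-degree torus approximations of the AND function and $\mathrm{ACC}^0$ circuits. arXiv:2611.32163, 2026.

\bibitem{Raz} A.~A.~Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. \emph{Math.\ Notes} 41, 1987.

\bibitem{Riv} T.~J.~Rivlin. \emph{Chebyshev Polynomials}. Second edition, Wiley, 1990.

\bibitem{RS} B.~Rossman and S.~Srinivasan. Separation of $\AC^0[\oplus]$ formulas and circuits. arXiv:1702.03625, 2017.

\bibitem{Sam} A.~Samorodnitsky. On the entropy of a noisy function. \emph{IEEE Trans.\ Inform.\ Theory} 62, 2016.

\bibitem{Smo} R.~Smolensky. On representations by low-degree polynomials. In \emph{Proc.\ FOCS}, 1993.

\bibitem{SV} S.~Srinivasan and S.~Venkitesh. On the probabilistic degree of an $n$-variate Boolean function. arXiv:2107.03171, 2021.

\bibitem{Tar} J.~Tarui. Probabilistic polynomials, $\AC^0$ functions and the polynomial-time hierarchy. \emph{Theoret.\ Comput.\ Sci.} 113, 1993.

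\end{thebibliography}
}

\end{document}
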